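\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\rd}{{\rm d}}
\newcommand{\e}{{\rm e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\eps}{\epsilon}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\Sym}{\mathrm{Sym}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Linear growth of eigenvalue multiplicities]{Linear growth of eigenvalue multiplicities for Schr\"odinger operators on surfaces and for planar membranes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every compact Riemannian surface, and for every $k$, there is a smooth potential $V$ such that the eigenvalue $\lambda_k$ of $-\Delta_g+V$ has multiplicity $k$. The same multiplicity occurs for the Dirichlet Laplacian on a smooth connected planar domain. Hence the upper bounds of Besson and Nadirashvili, which are linear in $k$, have the correct order in both settings, and no bound of order $\sqrt k$ holds.
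\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{Eigenvalues of high multiplicity}
Let $(M,g)$ be a compact connected Riemannian surface whose boundary is smooth or empty. For a real potential $V\in C^\infty(M)$, consider
\begin{equation*}
-\Delta_g+V\quad\mbox{on } L^2(M),
\end{equation*}
with the Dirichlet condition if $\partial M\neq\emptyset$. We list the eigenvalues with multiplicity, starting from index zero,
\[
\lambda_0<\lambda_1\leq\lambda_2\leq\ldots.
\]
Cheng \cite{Ch} discovered that the multiplicity of $\lambda_k$ is bounded in terms of $k$ and the topology of $M$. Besson \cite{Be} and Nadirashvili \cite{Na} obtained bounds that are linear in $k$. On the other hand, the multiplicities of the round sphere are only of order $\sqrt k$. The problem is to find the true order of growth. We show that it is linear.

\begin{theorem}\label{thm surface}
Let $(M,g)$ be as above, and let $k\geq1$. Then there is a real potential $V\in C^\infty(M)$ such that the eigenvalues of $-\Delta_g+V$ satisfy
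\begin{equation}\label{pattern}
\lambda_{k-1}<\lambda_k=\lambda_{k+1}=\ldots=\lambda_{2k-1}<\lambda_{2k}.
\end{equation}
Moreover, $V$ can be chosen with the following properties.
\begin{enumerate}
\item[(a)] $\lambda_k=0$, and $\|V\|_{L^1(M)}$ is smaller than any given positive number.
\item[(b)] If $\psi_1,\ldots,\psi_k$ is a real basis of the eigenspace of $\lambda_k$, then the products $\psi_j\psi_l$, $j\leq l$, are linearly independent.
\end{enumerate}
\end{theorem}

Property (b) is the transversality condition of Arnold \cite{Ar} and Colin de Verdi\`ere \cite{CdV88} for variations of the potential. It allows us to transfer the result to membranes, where there is no potential and the metric is Euclidean.

\begin{theorem}\label{thm domain}
For every $k\geq 1$ there is a bounded connected domain $\Omega\subset\R^2$ with smooth boundary whose Dirichlet eigenvalues satisfy \eqref{pattern}. It can be obtained from any given bounded connected smooth domain by removing finitely many disjoint closed disks.
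\end{theorem}

\subsection{Comparison with the upper bounds}
For a closed surface $(M,g)$, let $m_k(M,g)$ be the largest multiplicity of $\lambda_k$ over all smooth real potentials. Let $m_k^{\rm D}$ be the largest multiplicity of the Dirichlet eigenvalue $\lambda_k$ over all bounded connected smooth planar domains. In our indexing, the results of \cite{Be,Na} imply that $m_k(M,g)\leq 2k+5-2\chi(M)$, where $\chi$ is the Euler characteristic, and that $m_k^{\rm D}\leq 2k+1$; for the latter see also \cite{KKP}. We thus obtain the following.

\begin{corollary}\label{cor}
For all $k\geq1$,
\[
k\leq m_k(M,g)\leq 2k+5-2\chi(M),\qquad k\leq m_k^{\rm D}\leq 2k+1.
\]
\end{corollary}

The upper bounds were refined by M.~Hoffmann-Ostenhof, T.~Hoffmann-Ostenhof and Nadirashvili \cite{HHN} for the sphere. For surfaces with boundary they were refined by T.~Hoffmann-Ostenhof, Michor and Nadirashvili \cite{HMN}, Berdnikov \cite{Ber}, and B\'erard and Helffer \cite{BH}. These refinements concern the additive constant.

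There were good reasons to expect that a much better bound holds. The proofs rest on Courant's nodal domain theorem, which is not asymptotically sharp for a fixed operator. Moreover, for a fixed smooth operator on a closed surface, the Weyl law with sharp remainder \cite{Ho} shows that the multiplicity of $\lambda_k$ is $\mathcal O(\sqrt k)$. To our knowledge, no examples growing faster than $\sqrt k$ were known, either on a fixed surface or among connected planar domains. Corollary~\ref{cor} rules out every uniform bound of the form $o(k)$.

Colin de Verdi\`ere \cite{CdV87} showed that there is no restriction on multiplicities in dimension three and higher. On surfaces, he produced large multiplicities of $\lambda_1$ by letting the genus grow; see S\'evennec \cite{Se} for upper bounds in that regime. In Theorem \ref{thm surface}, both the surface and the metric are fixed.

\begin{remark}
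(i) We determine the order of growth, but not the leading constant, which lies between $1$ and $2$.

\noindent (ii) We do not settle the problem for the Laplace--Beltrami operator without potential on a closed surface, nor for simply connected planar domains. The construction uses a correction of the potential whose sign we do not control.
\end{remark}

\subsection{Resonators that do not interact}
A disjoint union of $k$ identical resonators has eigenvalues of multiplicity $k$. Once the resonators are connected, each such eigenvalue splits according to a $k\times k$ interaction matrix. We have to make this matrix vanish while creating only $\mathcal O(k)$ lower eigenvalues.

Each of our resonators is a pair of small potential wells. Its even state contributes one low eigenvalue, and its odd state is a dipole. Identify $\R^2$ with $\C$, and let $\Gamma(z):=-\frac1{2\pi}\log|z|$. Two dipoles located at $z$ and $w$ and pointing in the direction $\omega$ interact through
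\begin{equation}\label{magic}
(\omega\cdot\nabla_z)(\omega\cdot\nabla_w)\Gamma(z-w)=-\frac{1}{2\pi}\re\frac{\omega^2}{(z-w)^2}.
\end{equation}
For $\omega=\e^{\I\pi/4}$, this vanishes for \emph{all} real $z\neq w$. Thus any number of dipoles on a line, tilted by $45$ degrees, are decoupled to leading order. This is the planar version of the ``magic angle'' of dipolar coupling, familiar from the theory of molecular aggregates \cite{KRE}. At the same time, the pairwise products of the dipole fields are linearly independent. A small additional potential can therefore cancel all remaining interactions.

To make this exact, we split a Birman--Schwinger operator into a resonant part of finite rank and a remainder, and then apply a topological argument. A scheme of this type, based on an operator version of Rouch\'e's theorem, is used in \cite{Cu} to produce complex eigenvalues. Here we use Brouwer's theorem, as in Colin de Verdi\`ere's work on stable multiplicities \cite{CdV87,CdV88}. Birman--Schwinger expansions for shrinking wells are classical \cite{AGHH}. The replacement of a potential by small holes is due to Rauch and Taylor \cite{RT} and Cioranescu and Murat \cite{CM}. We prove the versions of these tools that we need.

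\subsection*{Notation}
All function spaces are real. We fix $k\geq1$ and $\omega:=\e^{\I\pi/4}$, and write $\partial_1F$, $\partial_2F$ for the derivatives of $F(z,w)$ in the direction $\omega$ with respect to $z$ and $w$. Lebesgue measure on $\C$ is denoted by $\rd z$, and $D(z,r)$ is an open disk. The space $\Sym_k$ of real symmetric $k\times k$ matrices carries the operator norm, and $\mathcal B$ is its closed unit ball. The \emph{index} of a quadratic form or self-adjoint operator is the maximal dimension of a subspace on which it is negative definite. Implicit constants may depend on $k$ and on objects fixed earlier in the argument, but are uniform in $S\in\mathcal B$.

\section{Dipoles and Green functions}\label{sec green}

We begin with two elementary facts. Let
\[
B=\begin{pmatrix}B_{11}&B_{12}\\ B_{21}&B_{22}\end{pmatrix}
\]
be a bounded self-adjoint operator on an orthogonal sum of two Hilbert spaces, with $B_{22}$ invertible. Then $B$ is congruent to $F\oplus B_{22}$, where $F:=B_{11}-B_{12}B_{22}^{-1}B_{21}$ is the Schur complement. In particular, if $F=0$, then $B$ has the same index as $B_{22}$, and
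\begin{equation}\label{schur}
\ker B=\{(p,-B_{22}^{-1}B_{21}p)\},
\end{equation}
where $p$ ranges over the first summand.

\begin{lemma}\label{lem brouwer}
If $\Phi:\mathcal B\to\Sym_k$ is continuous and $\|\Phi(S)-S\|\leq1$ for all $S\in\mathcal B$, then $\Phi$ has a zero.
\end{lemma}

\begin{proof}
Apply Brouwer's fixed point theorem to $S\mapsto S-\Phi(S)$.
\end{proof}

\subsection{Products of dipole fields}
The resonators will be placed at the points $1,\ldots,k\in\C$. The corresponding dipole fields are
\[
u_j(z):=(\omega\cdot\nabla_w)\Gamma(z-w)\big|_{w=j}=\frac1{2\pi}\re\frac{\omega}{z-j},\qquad j=1,\ldots,k.
\]
We set
\[
O:=D(\I,1/2),\qquad Z:=\bigcup_{j=1}^k\overline{D(j,1/4)}.
\]
These two sets are a positive distance apart.

\begin{lemma}\label{lem products}
The functions $u_ju_l$, $1\leq j\leq l\leq k$, are linearly independent on $O$.
\end{lemma}

\begin{proof}
Suppose that $\sum_{j,l}c_{jl}u_ju_l=0$ on $O$ with $c\in\Sym_k$. We have
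\[
4\pi u_j=\frac{\omega}{z-j}+\frac{\overline\omega}{\overline z-j}.
\]
Applying $\partial_z\partial_{\overline z}$ to the relation removes the holomorphic and antiholomorphic terms and gives
\[
\sum_{j,l}\frac{c_{jl}}{(z-j)^2(\overline z-l)^2}=0,\qquad z\in O.
\]
A holomorphic function of $(z,w)$ that vanishes for $w=\overline z$, $z\in O$, has zero Taylor series at $(\I,-\I)$. Hence the rational function $\sum c_{jl}(z-j)^{-2}(w-l)^{-2}$ vanishes identically. Multiplying by $(z-j)^2(w-l)^2$ and letting $(z,w)\to(j,l)$, we get $c_{jl}=0$.
\end{proof}

By Lemma \ref{lem products}, the map $W\mapsto(\int Wu_ju_l\,\rd z)_{j,l}$ from $C_c^\infty(O)$ to $\Sym_k$ is onto. We fix a linear right inverse $S\mapsto W_S$, so that
\begin{equation}\label{dual}
\int_O W_S\,u_ju_l\,\rd z=S_{jl},\qquad S\in\Sym_k.
\end{equation}
Linear independence of finitely many vectors in $L^1(O)$ is an open condition. We can therefore fix $\kappa>0$ such that
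\begin{equation}\label{open}
\max_j\|v_j-u_j\|_{L^2(O)}\leq 2\kappa\quad\Longrightarrow\quad (v_jv_l)_{j\leq l}\mbox{ are linearly independent}.
\end{equation}

\subsection{The background operator}
Choose an isothermal coordinate $x\in D(0,1)$ on a small neighborhood of an interior point of $M$. Let $V_0\geq0$ be a smooth function that vanishes on this chart but not identically; its $L^1$ norm may be as small as we like. The form
\[
\q_0[u]:=\int_M(|\nabla u|^2+V_0u^2)\,\rd v_g,\qquad u\in H^1_0(M),
\]
is positive definite. Here $H^1_0(M)=H^1(M)$ if $M$ is closed. The Dirichlet integral is conformally invariant, so in the chart the Green function of $\q_0$ equals $\Gamma(x-y)+\gamma(x,y)$. The function $\gamma$ is harmonic in each variable, and hence smooth.

For small $\delta>0$, we use the coordinate $z=x/\delta$, whose range contains $\overline O\cup Z$. In this coordinate the Green function is
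\begin{equation}\label{G0}
G_0(z,w)=\Gamma(z-w)+\frac1{2\pi}\log\frac1\delta+\gamma(\delta z,\delta w).
\end{equation}
If $W$ is smooth and compactly supported in the chart, then $W\,\rd z=\widetilde W\,\rd v_g$ for some $\widetilde W\in C^\infty(M)$. Adding $\int Wu^2\,\rd z$ to $\q_0$ thus amounts to adding a smooth potential with $L^1(M)$ norm $\int|W|\,\rd z$. We define
\[
\q_S[u]:=\q_0[u]+\delta\int_OW_S\,u^2\,\rd z,\qquad S\in\mathcal B.
\]

\begin{proposition}\label{prop green}
If $\delta$ is sufficiently small, then $\q_S\geq\frac12\q_0$ for all $S\in\mathcal B$, and the Green function $G_S$ of $\q_S$ has the following properties.
\begin{enumerate}
\item[(i)] The function $H_S(z,w):=G_S(z,w)-\Gamma(z-w)$ is smooth on $Z\times Z$, and $w\mapsto G_S(\cdot,w)$ is a smooth map from $Z$ to $L^2(O)$. Both depend continuously on $S$, together with all derivatives.
\item[(ii)] The matrix $A(S):=(\partial_1\partial_2H_S(j,l))_{j,l=1}^k$ satisfies
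\[
\|\delta^{-1}A(S)+S\|\leq 1/2.
\]
\item[(iii)] $\|\partial_2G_S(\cdot,j)-u_j\|_{L^2(O)}\leq\kappa$ for $j=1,\ldots,k$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathsf G$ be the integral operator on $L^2(O,\rd z)$ with kernel $G_0$. By \eqref{G0}, $\|\mathsf G\|=\mathcal O(\log\frac1\delta)$. If $\iota$ is the restriction map from $(H_0^1(M),\q_0)$ to $L^2(O)$, then $\mathsf G=\iota\iota^*$, so that $\int_Ou^2\,\rd z\leq\|\mathsf G\|\,\q_0[u]$. This gives $\q_S\geq\frac12\q_0$ for small $\delta$.

By a Neumann series,
\[
N_S:=(I+\delta\,\mathsf GW_S)^{-1}=I+\mathcal O(\delta\log\tfrac1\delta).
\]
For $z,w\in Z$, the resolvent identity yields $G_S(\cdot,w)=N_SG_0(\cdot,w)$ on $O$, and
\[
G_S(z,w)=G_0(z,w)-\delta\,\big\langle G_0(\cdot,z),W_SN_SG_0(\cdot,w)\big\rangle_{L^2(O)}.
\]
These formulas imply (i). By \eqref{G0}, we have $\partial_2G_0(\cdot,j)=u_j+\mathcal O(\delta)$ in $L^2(O)$, and (iii) follows. Finally, differentiating the last display and using \eqref{G0} and \eqref{dual}, we find
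\[
A(S)_{jl}=\mathcal O(\delta^2)-\delta\int_OW_Su_ju_l\,\rd z+\mathcal O(\delta^2\log\tfrac1\delta)
=-\delta S_{jl}+\mathcal O(\delta^2\log\tfrac1\delta).
\]
This proves (ii).
\end{proof}

\subsection{A single resonator}
For $0\leq\rho\in C_c^\infty(\C)$, let $T$ be the compact self-adjoint operator on $\mathcal K:=L^2(\C,\rho\,\rd\zeta)$ given by
\[
(Tf)(\zeta):=\int\Gamma(\zeta-\zeta')f(\zeta')\rho(\zeta')\,\rd\zeta'.
\]

\begin{lemma}\label{lem dimer}
There are $0\leq\rho\in C_c^\infty(D(0,2))$ and a unit vector $\phi\in\mathcal K$ such that
\begin{gather}
T\phi=\phi,\qquad \int\phi\,\rho\,\rd\zeta=0,\qquad \int\zeta\,\phi\,\rho\,\rd\zeta=b\,\omega\quad\mbox{with } b>0,\label{dimer 1}\\
\langle f,Tf\rangle\leq\tfrac12\|f\|^2\qquad\mbox{for all } f\in\mathcal K \mbox{ orthogonal to } 1 \mbox{ and }\phi.\label{dimer 2}
\end{gather}
The mass $m:=\int\rho\,\rd\zeta$ can be taken arbitrarily small.
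\end{lemma}

\begin{proof}
Let $0\leq\beta\in C_c^\infty(D(0,1))$ be radial with integral one. For $0<\eta<1/2$ put
\[
\rho_\eta(\zeta):=\eta^{-2}\beta\Big(\frac{\zeta-\omega}{\eta}\Big)+\eta^{-2}\beta\Big(\frac{\zeta+\omega}{\eta}\Big),
\]
and let $T_\eta$ be the corresponding operator. The indicator functions $\mathbf 1_\pm$ of $D(\pm\omega,\eta)$ are orthonormal in $L^2(\rho_\eta)$. Let $P$ be the orthogonal projection onto their span. Rescaling each of the two disks to unit size, we see that
\[
T_\eta=\ell P+\mathcal O(1),\qquad \ell:=\frac1{2\pi}\log\frac1\eta,
\]
in operator norm.

The operator $T_\eta$ preserves parity under $\zeta\mapsto-\zeta$. On odd functions, $P$ has rank one. Hence, for small $\eta$, the odd part of $T_\eta$ has a simple eigenvalue $\mu=\ell+\mathcal O(1)$ with normalized eigenfunction
\[
\phi_\eta=2^{-1/2}(\mathbf 1_+-\mathbf 1_-)+\mathcal O(1/\ell),
\]
and the rest of its spectrum is $\mathcal O(1)$. On even functions orthogonal to $1$, we have $P=0$. It follows that $\langle f,T_\eta f\rangle\leq\frac\mu2\|f\|^2$ for $f\perp1,\phi_\eta$ and small $\eta$.

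The reflection in the line $\R\omega$ commutes with $T_\eta$ and fixes $\mathbf 1_\pm$. By simplicity and the last display, it fixes $\phi_\eta$. Thus $\int\zeta\phi_\eta\rho_\eta\,\rd\zeta$ is a real multiple of $\omega$, and it tends to $\sqrt2\,\omega$ as $\eta\to0$. We take $\rho:=\rho_\eta/\mu$ and $\phi:=\sqrt\mu\,\phi_\eta$. Then $T=T_\eta/\mu$ and $m=2/\mu$, and all claims follow.
\end{proof}

\section{Construction of the potential}\label{sec potential}

In this section we prove Theorem \ref{thm surface}. Fix $\delta$ as in Proposition \ref{prop green} and $\rho,\phi$ as in Lemma \ref{lem dimer}. For $0<\eps<1/8$ and $S\in\mathcal B$, let $V_{S,\eps}$ be the smooth potential for which $-\Delta_g+V_{S,\eps}$ has the quadratic form
\[
\q_{S,\eps}[u]:=\q_S[u]-\sum_{j=1}^k\int u(j+\eps\zeta)^2\rho(\zeta)\,\rd\zeta.
\]
Then
\begin{equation}\label{L1}
\|V_{S,\eps}\|_{L^1(M)}\leq\|V_0\|_{L^1(M)}+\delta\int_O|W_S|\,\rd z+km,
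\end{equation}
which we can make as small as we wish by the choice of $V_0$, $\delta$ and $\rho$. We will show that for small $\eps$ there is an $S\in\mathcal B$ such that $\q_{S,\eps}$ has index $k$ and a kernel of dimension $k$. Throughout,
\[
L:=\frac1{2\pi}\log\frac1\eps.
\]

\textbf{Step 1: The Birman--Schwinger operator.}
Equip $H^1_0(M)$ with the inner product $\q_S$, and define the compact operator
\[
J:H^1_0(M)\to\mathcal K^k,\qquad (Ju)_j(\zeta):=u(j+\eps\zeta).
\]
The form $\q_{S,\eps}$ is represented by $I-J^*J$. Set $K:=JJ^*$. The operators $J^*J$ and $K$ have the same nonzero eigenvalues, with multiplicity. Hence $\q_{S,\eps}$ has the same index as $I-K$, and $J^*$ maps $\ker(I-K)$ bijectively onto $\ker(-\Delta_g+V_{S,\eps})$. We have
\begin{equation}\label{Jstar}
(J^*f)(z)=\sum_{l=1}^k\int G_S(z,l+\eps\zeta')f_l(\zeta')\rho(\zeta')\,\rd\zeta'.
\end{equation}
Since $\Gamma(\eps\zeta)=\Gamma(\zeta)+L$, it follows that
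\begin{equation}\label{K}
K=T^{\oplus k}+mL\,\Pi+R.
\end{equation}
Here $\Pi$ is the orthogonal projection onto the $k$-dimensional space $\mathcal C$ of vectors with constant components. The $(j,l)$ block of $R$ has the kernel $r_{jl}(j+\eps\zeta,l+\eps\zeta')$, where
\[
r_{jj}:=H_S,\qquad r_{jl}(z,w):=H_S(z,w)+\Gamma(z-w)\quad\mbox{for } j\neq l.
\]
Each $r_{jl}$ is smooth on $\overline{D(j,1/4)}\times\overline{D(l,1/4)}$, uniformly in $S$. By \eqref{magic} and $\omega^2=\I$, the term $\Gamma$ does not contribute to the mixed derivative at $(j,l)$. Therefore
\begin{equation}\label{mixed}
\partial_1\partial_2r_{jl}(j,l)=A(S)_{jl}\qquad\mbox{for all } j,l.
\end{equation}

Let $\Pi':=I-\Pi$ be the projection onto vectors whose components have mean zero. On such vectors, we may subtract from the kernel of $R$ its value at $\zeta'=0$, which leaves a kernel of size $\mathcal O(\eps)$. If $\Pi'$ is applied on both sides, we may do the same in $\zeta$, and what remains is
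\begin{equation}\label{taylor}
\eps^2(\zeta\cdot\nabla_z)(\zeta'\cdot\nabla_w)r_{jl}(j,l)+\mathcal O(\eps^3).
\end{equation}
Consequently,
\begin{equation}\label{R bounds}
\|R\|=\mathcal O(1),\qquad\|R\Pi'\|=\mathcal O(\eps),\qquad\|\Pi'R\Pi'\|=\mathcal O(\eps^2).
\end{equation}
Let $\phi_j\in\mathcal K^k$ be the vector with $j$-th component $\phi$ and all other components zero. From \eqref{dimer 1}, \eqref{mixed} and \eqref{taylor} we get
\begin{equation}\label{R resonant}
\langle\phi_j,R\phi_l\rangle=\eps^2b^2A(S)_{jl}+\mathcal O(\eps^3).
\end{equation}

\textbf{Step 2: The nonresonant part.}
Let $\mathcal P$ be the span of the orthonormal vectors $\phi_1,\ldots,\phi_k$. It is orthogonal to $\mathcal C$, and we write
\[
\mathcal K^k=\mathcal P\oplus\mathcal Q,\qquad \mathcal Q=\mathcal C\oplus\mathcal N
\]
as orthogonal sums. Subscripts will denote the corresponding blocks of an operator. Since $T\phi=\phi$ and $\Pi\phi_j=0$, formula \eqref{K} gives
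\begin{equation}\label{blocks}
I-K=\begin{pmatrix}-R_{\mathcal{PP}}&-R_{\mathcal{PQ}}\\-R_{\mathcal{QP}}&B\end{pmatrix},\qquad B:=(I-K)_{\mathcal{QQ}}.
\end{equation}

\begin{lemma}\label{lem nonresonant}
For small $\eps$ and all $S\in\mathcal B$, the operator $B$ is invertible and has index $k$. Moreover,
\[
\|B^{-1}R_{\mathcal{QP}}\|=\mathcal O(\eps/L).
\]
\end{lemma}

\begin{proof}
By \eqref{K}, \eqref{R bounds} and \eqref{dimer 2},
\[
B_{\mathcal{CC}}=-mL\,I+\mathcal O(1),\qquad \|B_{\mathcal{NC}}\|=\mathcal O(1),\qquad B_{\mathcal{NN}}\geq\tfrac12-\mathcal O(\eps^2)\geq\tfrac14.
\]
Hence the Schur complement
\[
\Sigma:=B_{\mathcal{CC}}-B_{\mathcal{CN}}B_{\mathcal{NN}}^{-1}B_{\mathcal{NC}}=-mL\,I+\mathcal O(1)
\]
is negative definite for small $\eps$, with $\|\Sigma^{-1}\|=\mathcal O(1/L)$. Thus $B$ is invertible, its index is $\dim\mathcal C=k$, and $\|B^{-1}\|=\mathcal O(1)$. For $c\in\mathcal C$ we have the better bound
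\[
B^{-1}c=\big(\Sigma^{-1}c,\,-B_{\mathcal{NN}}^{-1}B_{\mathcal{NC}}\Sigma^{-1}c\big)=\mathcal O(\|c\|/L).
\]
By \eqref{R bounds}, $\|R_{\mathcal{CP}}\|=\mathcal O(\eps)$ and $\|R_{\mathcal{NP}}\|=\mathcal O(\eps^2)$. Hence $\|B^{-1}R_{\mathcal{QP}}\|=\mathcal O(\eps/L+\eps^2)=\mathcal O(\eps/L)$.
\end{proof}

\textbf{Step 3: The resonant part.}
We use the basis $(\phi_j)$ to regard the Schur complement of $B$ in \eqref{blocks} as a matrix,
\[
F_\eps(S):=-R_{\mathcal{PP}}-R_{\mathcal{PQ}}B^{-1}R_{\mathcal{QP}}\in\Sym_k.
\]
It is continuous in $S$ by Proposition \ref{prop green}(i). Since $\|R_{\mathcal{PQ}}\|=\mathcal O(\eps)$, Lemma \ref{lem nonresonant} and \eqref{R resonant} show that
\[
F_\eps(S)=-\eps^2b^2A(S)+\mathcal O(\eps^2/L).
\]
Recall that $\delta$ and $b$ are fixed. By Proposition \ref{prop green}(ii), for all small $\eps$,
\[
\big\|(\delta\eps^2b^2)^{-1}F_\eps(S)-S\big\|\leq\tfrac12+\mathcal O(1/L)\leq1,\qquad S\in\mathcal B.
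\]
Lemma \ref{lem brouwer} now provides $S=S(\eps)\in\mathcal B$ with $F_\eps(S)=0$.

\begin{proof}[Conclusion of the proof of Theorem \ref{thm surface}]
Let $S=S(\eps)$ and $V:=V_{S,\eps}$. By \eqref{schur} and Lemma \ref{lem nonresonant}, the operator $I-K$ has index $k$, and its kernel has the basis
\[
f^{(j)}:=\phi_j+B^{-1}R_{\mathcal{QP}}\phi_j=\phi_j+\mathcal O(\eps/L),\qquad j=1,\ldots,k.
\]
By Step 1, $-\Delta_g+V$ has exactly $k$ negative eigenvalues, and zero is an eigenvalue of multiplicity exactly $k$. Together with \eqref{L1}, this proves \eqref{pattern} and (a).

Property (b) does not depend on the basis, so we may take $\psi_j:=(\eps b)^{-1}J^*f^{(j)}$. We expand $G_S$ in its second variable in \eqref{Jstar}. Proposition \ref{prop green}(i) and \eqref{dimer 1} then give
\[
\psi_j=\partial_2G_S(\cdot,j)+\mathcal O(\eps)+\mathcal O(1/L)\qquad\mbox{in } L^2(O).
\]
By Proposition \ref{prop green}(iii), $\|\psi_j-u_j\|_{L^2(O)}\leq2\kappa$ for small $\eps$. Now (b) follows from \eqref{open}.
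\end{proof}

\section{Planar domains}\label{sec domains}

Let $\Omega_0\subset\R^2$ be a bounded connected domain with smooth boundary. For $U\in C(\overline{\Omega_0})$ with $U\geq1$, let $\mathcal R_U:=(-\Delta+U)^{-1}$ on $L^2(\Omega_0)$, with the Dirichlet condition.

For $h>0$, let $\Lambda_h$ be the set of $a\in2h\Z^2$ such that the square $Q_a:=a+[-h,h]^2$ lies in $\Omega_0$. Put
\[
c_a:=\frac{2h^2U(a)}{\pi},\qquad r_a:=h\,\e^{-1/c_a},\qquad \Omega_{U,h}:=\Omega_0\setminus\bigcup_{a\in\Lambda_h}\overline{D(a,r_a)}.
\]
Since $r_a<h$, the closed disks are disjoint and contained in $\Omega_0$. Thus $\Omega_{U,h}$ is connected and has smooth boundary. Let $\mathcal R_{U,h}$ be the inverse of its Dirichlet Laplacian, extended by zero to an operator on $L^2(\Omega_0)$. The next lemma is a version with parameters of the theorem of Cioranescu and Murat \cite{CM}, and the proof uses their test functions.

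\begin{lemma}\label{lem holes}
Let $\mathcal U\subset C(\overline{\Omega_0})$ be a compact set of functions $U\geq1$. For each $h$, the map $U\mapsto\mathcal R_{U,h}$ is norm continuous on $\mathcal U$, and
\[
\lim_{h\to0}\,\sup_{U\in\mathcal U}\|\mathcal R_{U,h}-\mathcal R_U\|=0.
\]
\end{lemma}

\begin{proof}
Let $U_n\to U$ in $\mathcal U$, let $f_n\rightharpoonup f$ weakly in $L^2(\Omega_0)$, and set $y_n:=\mathcal R_{U_n,h_n}f_n$. All the resolvents are compact, and $\mathcal R_{U_n}\to\mathcal R_U$ in norm. It is therefore enough to prove that $y_n\to\mathcal R_{U,h}f$ in $L^2$ if $h_n=h$ for all $n$, and that $y_n\to\mathcal R_Uf$ in $L^2$ if $h_n\to0$. The sequence $(y_n)$ is bounded in $H_0^1(\Omega_0)$. Passing to a subsequence, we may assume that it converges to some $y$, weakly in $H^1_0(\Omega_0)$ and strongly in $L^2$. It remains to identify $y$.

1. Suppose that $h_n=h$. The radii converge, so $y$ vanishes almost everywhere on the limiting disks. As $\Omega_{U,h}$ is smooth, this means that $y\in H^1_0(\Omega_{U,h})$. Every $\varphi\in C_c^\infty(\Omega_{U,h})$ is supported in $\Omega_{U_n,h}$ for large $n$. Hence $-\Delta y=f$ in $\Omega_{U,h}$, that is, $y=\mathcal R_{U,h}f$.

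2. Suppose that $h=h_n\to0$, and let $c_a,r_a$ correspond to $U_n$. Define
\[
w_n(x):=\max\Big(0,\,1-c_a\log\frac{h}{|x-a|}\Big)\quad\mbox{for } x\in D(a,h),\ a\in\Lambda_h,
\]
and $w_n:=1$ elsewhere. This function is Lipschitz and vanishes on the holes. Moreover,
\[
\int|\nabla w_n|^2\,\rd x=\sum_a2\pi c_a=\mathcal O(1),\qquad \int|1-w_n|^2\,\rd x=\mathcal O\Big(\sum_ac_a^2h^2\Big)=\mathcal O(h^4).
\]
Thus $w_n\to1$ and $\nabla w_n\rightharpoonup0$ in $L^2$. Let $\varphi\in C_c^\infty(\Omega_0)$ and $g_n:=\varphi y_n$. Testing the equation for $y_n$ with $w_n\varphi$ gives
\begin{equation}\label{test}
\int w_n\nabla y_n\cdot\nabla\varphi-\int y_n\nabla\varphi\cdot\nabla w_n+\int\nabla g_n\cdot\nabla w_n=\int f_nw_n\varphi.
\end{equation}
The first integral tends to $\int\nabla y\cdot\nabla\varphi$, the second to zero, and the right-hand side to $\int f\varphi$.

To treat the third integral, note that $w_n$ is harmonic in each annulus $r_a<|x-a|<h$, and that $g_n$ vanishes on the inner circle. Let $\overline g_{n,a}$ be the mean of $g_n$ over the outer circle. Green's formula gives
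\[
\int\nabla g_n\cdot\nabla w_n=\sum_a2\pi c_a\,\overline g_{n,a}=\sum_aU_n(a)\,|Q_a|\,\overline g_{n,a}.
\]
By the trace and Poincar\'e inequalities and scaling, $\overline g_{n,a}$ differs from the mean of $g_n$ over $Q_a$ by at most $C\|\nabla g_n\|_{L^2(Q_a)}$, with an absolute constant $C$. There are $\mathcal O(h^{-2})$ squares, and they cover the support of $\varphi$ for large $n$. By the Cauchy--Schwarz inequality,
\[
\int\nabla g_n\cdot\nabla w_n=\sum_aU_n(a)\int_{Q_a}g_n+\mathcal O(h\|\nabla g_n\|_{L^2})\longrightarrow\int Uy\varphi.
\]
Hence \eqref{test} yields $-\Delta y+Uy=f$, that is, $y=\mathcal R_Uf$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm domain}]
Apply Theorem \ref{thm surface} to $M=\overline{\Omega_0}$ with the Euclidean metric. Let $\psi_1,\ldots,\psi_k$ be an orthonormal basis of $\mathcal E:=\ker(-\Delta+V)$. By property (b), there is a linear map $S\mapsto Y_S$ from $\Sym_k$ to $C_c^\infty(\Omega_0)$ with
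\[
\int Y_S\psi_j\psi_l\,\rd x=S_{jl}.
\]
Choose $E>0$ so large that
\[
U_{S,t}:=E+V+tY_S\geq1\qquad\mbox{for all } S\in\mathcal B,\ t\in[0,1],
\]
and write $\mathcal R_*:=\mathcal R_{E+V}$. The operator $E^{-1}-\mathcal R_*$ has kernel $\mathcal E$. On $\mathcal E^\perp$ it is invertible and has index $k$.

If $\mathcal R$ is self-adjoint and close to $\mathcal R_*$ in norm, then the compression of $E^{-1}-\mathcal R$ to $\mathcal E^\perp$ is still invertible with index $k$. Its Schur complement $\Psi(\mathcal R)\in\Sym_k$ depends continuously on $\mathcal R$, and
\[
\Psi(\mathcal R)_{jl}=-\langle\psi_j,(\mathcal R-\mathcal R_*)\psi_l\rangle+\mathcal O(\|\mathcal R-\mathcal R_*\|^2).
\]
We apply Lemma \ref{lem holes} to the compact family $\{U_{S,t}:S\in\mathcal B\}$. For each small $t>0$, it gives an $h=h(t)$ such that $\|\mathcal R_{U_{S,t},h}-\mathcal R_{U_{S,t}}\|\leq t^2$ for all $S\in\mathcal B$. By the resolvent identity,
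\[
\mathcal R_{U_{S,t},h}=\mathcal R_*-t\,\mathcal R_*Y_S\mathcal R_*+\mathcal O(t^2).
\]
Since $\mathcal R_*\psi_j=E^{-1}\psi_j$, we obtain
\[
E^2t^{-1}\Psi(\mathcal R_{U_{S,t},h})=S+\mathcal O(t).
\]
The left-hand side is continuous in $S$, again by Lemma \ref{lem holes}. For small $t$, Lemma \ref{lem brouwer} shows that it vanishes at some $S\in\mathcal B$.

For this $S$, let $\Omega:=\Omega_{U_{S,t},h}$. By \eqref{schur}, the number $E^{-1}$ is an eigenvalue of $\mathcal R_{U_{S,t},h}$ of multiplicity exactly $k$, and exactly $k$ eigenvalues are larger. The nonzero eigenvalues of this operator are the reciprocals of the Dirichlet eigenvalues of $\Omega$. Hence the latter satisfy \eqref{pattern}, with $\lambda_k=E$.
\end{proof}

\end{document}
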